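\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Twisted McKay Correspondence\\ for Abelian Stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\begin{abstract}
\noindent
We prove the twisted derived equivalence conjectured by Baranovsky and Petrov,
in all dimensions, for every projective crepant resolution of a quotient with
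abelian stabilizers, and for iterations of such resolutions.
\end{abstract}

\section{Introduction}

Let a finite group $G$ act faithfully on a smooth irreducible quasi-projective
variety $U$ over $\C$, and assume that
\begin{enumerate}
\item[(i)] the stabilizer of each point $x$ is contained in $SL(T_xU)$, and
\item[(ii)] we are given a crepant resolution $X \to U/G$.
\end{enumerate}
The categorical McKay correspondence predicts that $D^b_G(U) \simeq D^b(X)$.
Baranovsky and Petrov \cite{BP} asked what becomes of it when the action is
twisted by a class $\alpha \in H^2(G, \C^*)$. Such a class defines a Brauer
class on the smooth locus of $U/G$. They computed the group $B_G(U)$ of those
$\alpha$ for which this Brauer class extends to $X$, showed that the two twisted
derived categories then have periodic cyclic homology of equal dimension, and
proposed the following

\bigskip
\noindent
\textbf{Conjecture.} \textit{If $\alpha \in B_G(U)$, then
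$D^b_{G, \alpha}(U) \simeq D^b(X, \alpha)$.}

\bigskip
\noindent
For $\alpha = 0$ the basic known cases are the $G$-Hilbert scheme under the
condition $\dim X \times_{U/G} X \leq \dim X + 1$, cf. \cite{BKR}, linear
symplectic actions, cf. \cite{BK}, and projective resolutions in the toric case,
which includes linear actions of abelian groups, cf. \cite{Ka1}, \cite{Ka2}.
For $\alpha \neq 0$, Chen and Tseng \cite{CT} treat the Conjecture in the setting
of \cite{BKR}. Our main result puts no bound on the dimension of $U$ or of the
fibers of the resolution.

\begin{theorem}\label{main}
Assume that the stabilizers of the $G$-action are abelian and that
$X \to U/G$ is projective. Then every $\alpha \in Br(X)$ determines a Brauer class
on the stack $[U/G]$, and there is an equivalence
$$
D^b([U/G], \alpha) \simeq D^b(X, \alpha)
$$
which is linear over $U/G$ and is the identity over its smooth locus. In
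particular, the Conjecture holds for all $\alpha \in B_G(U)$.
\end{theorem}

The group $G$ itself need not be abelian. The construction is compatible with
further finite symmetries. Therefore it can be iterated, and it reaches
non-abelian stabilizers as well.

\begin{theorem}\label{tower}
Let $1 = G_0 \subset G_1 \subset \ldots \subset G_r = G$ be normal subgroups of
$G$. Put $U_0 = U$, and suppose that for $j = 1, \ldots, r$ the group
$G_j/G_{j-1}$ acts on $U_{j-1}$ with abelian stabilizers and
$U_j \to U_{j-1}/G_j$ is a $G$-equivariant projective crepant resolution. Then the
conclusions of Theorem \ref{main} hold for $X = U_r$.
\end{theorem}

In Theorem \ref{main} the resolution is toric \'etale locally, as we check in
Section 2. The difficulty is global. Kawamata's method splits a toric resolution
into elementary modifications, one for each extremal ray. Monodromy permutes the
local extremal rays, so the local factorizations need not patch, even for
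$\alpha = 0$. Moreover, $\alpha$ need not come from $U/G$. The example in Section 7
has nontrivial monodromy and a class of this kind.

We replace the factorization by a path in the space of coefficients of the mirror
polynomial. There is one coefficient for each global exceptional divisor, and
$\alpha$ enters through the phases of the coefficients. A path can avoid the
discriminant even when symmetry forces a real polarization to meet several walls
at once. In Sections 3--5 we turn the path into local equivalences, using sheaves
on a real torus. In Section 6 we glue them.

The expectation that such paths give equivalences comes from mirror symmetry.
It was realized for quasi-symmetric representations in \cite{HS}, \cite{HZ}, for
toric boundary divisors in \cite{SV} (building on \cite{GS}), and for surfaces in
\cite{BHH}. Constructible sheaves were applied to toric birational maps in
\cite{FLTZ2} and \cite{Zh}. Theorem \ref{step} below is a variant of the
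invariance of microlocal categories under deformation of a Liouville
hypersurface, cf. \cite{NS}, and its proof uses Kuo's idea of computing an
adjoint functor by wrapping, cf. \cite{Kuo}. We prove it directly, since gluing
requires control over symmetries and over restriction to faces.

\bigskip
\noindent
\textbf{Remark.} We do not prove the Conjecture for arbitrary non-abelian
stabilizers, nor for non-projective resolutions. See Section 8.

\section{Twisted categories and toric charts}

For Theorem \ref{tower} we need the base to be a stack. Let $Y$ be an irreducible
separated Deligne--Mumford stack of finite type with trivial generic stabilizer.
Assume that \'etale locally $Y$ is a quotient $V/A$, with $A \subset SL(V)$ finite
abelian. Let $Y_0$ be its smooth locus and $\cX \to Y$ the canonical smooth stack,
glued from the stacks $[V/A]$. \'Etale maps lift uniquely to canonical stacks,
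cf. \cite{Vi}. Let $f: X \to Y$ be a representable projective crepant resolution.
Both $\cX$ and $X$ contain $Y_0$.

We write $Br$ for the torsion in $H^2_{\acute{e}t}(-, \cO^*)$. Fix
$\alpha \in Br(X)$ and a gerbe representing it. Since $\cX \setminus Y_0$ has
codimension $\geq 2$, gerbes and twisted line bundles on $Y_0$ extend uniquely to
$\cX$ by purity, cf. \cite{Gr}. Thus we get a gerbe on $\cX$, also denoted by
$\alpha$. The letter $D$ stands for the stable $\infty$-category of quasi-coherent
complexes. All functors are $\C$-linear.

\begin{theorem}\label{stack}
There is a $Y$-linear equivalence $D(\cX, \alpha) \to D(X, \alpha)$ which is the
identity over $Y_0$.
\end{theorem}

Such an equivalence preserves the objects which are compact locally on $Y$.
By smoothness these form $D^b$. Hence Theorem \ref{main} is the case $Y = U/G$.
For Theorem \ref{tower}, apply Theorem \ref{stack} for $j = r, \ldots, 1$ to
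$$
[U_{j-1}/(G/G_{j-1})] \longrightarrow [(U_{j-1}/G_j)/(G/G_j)]
\longleftarrow [U_j/(G/G_j)].
$$
The stabilizers have determinant one, because the canonical bundle of $U_{j-1}$ is
pulled back from $U/G$. All the resulting Brauer classes agree at the generic
point, and this determines the class on $[U/G]$.

\bigskip
\noindent
Let $\mathbf{E}$ be the set of exceptional prime divisors of $f$. Take an $f$-ample
line bundle. A power of its restriction to $Y_0$ extends to a line bundle on $Y$.
So we can fix a divisor $\omega = \sum_{E \in \mathbf{E}} \omega_E E$ such that
$-\omega$ is $f$-ample. Fix also an integer $m_0 > 0$ which kills $\alpha$ and is
divisible by the orders of all the local groups $A$.

Let $\sigma = \R^n_{\geq 0}$, with generators $e_1, \ldots, e_n$, and let
$h(p) = \sum p_j$. Let $N \supset \Z^n$ be a lattice with $h(N) \subset \Z$, and
$M$ its dual. Then $A = N/\Z^n$ is a diagonal subgroup of $SL(n, \C)$. Put
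$$
Y_\sigma = \C^n/A = Spec\ R, \qquad \cX_\sigma = [\C^n/A], \qquad
\T = Spec\ \C[M].
$$
For $d \in \Z^n$ let $D_d = \sum d_j D_j$, where the $D_j$ are the coordinate
divisors. Let $S = \{v \in N \cap \sigma : h(v) = 1\}$ and
$S^\circ = S \setminus \{e_1, \ldots, e_n\}$.

A \textit{model} is such a lattice, with $n \leq \dim Y$ and $|A|$ dividing $m_0$,
together with a map $S^\circ \to \mathbf{E}$, $v \mapsto E(v)$, subject to one
condition. Put $\omega_v = \omega_{E(v)}$ and $\omega_{e_j} = 0$. We require a
unimodular fan $\Sigma$ with support $\sigma$ and set of ray generators $S$, on
which the piecewise linear function $v \mapsto \omega_v$ is strictly concave.
Write $p = \sum \ell_v(p) v$ for the expansion of $p$ in a cone of $\Sigma$
containing it. Then for all $\rho \in \R^S_{\geq 0}$ with $\sum \rho_v v = p$,
\begin{equation}\label{concave}
\sum \rho_v \omega_v \leq \sum \ell_v(p)\, \omega_v, \quad
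\textrm{with equality only if } \rho = \ell(p).
\end{equation}
The fan gives a resolution $X_\Sigma \to Y_\sigma$ with exceptional divisors $E_v$,
$v \in S^\circ$.

There are finitely many models. A face $\phi$ of $\sigma$, with the lattice
$N_\phi = N \cap \R\phi$, is again a model. A splitting $N = N_\phi \oplus N'$
identifies the corresponding open subset of $Y_\sigma$ with $Y_\phi \times \T'$,
where $\T'$ is a torus.

Let $Y'$ be an affine scheme \'etale over $Y$ and $y \in Y'$ a closed point. A
\textit{chart at $y$} is an \'etale map $g: Y' \to Y_\sigma \times \A^k$ with
$g(y) \in 0 \times \A^k$. To \textit{shrink} $Y'$ means to pass to an \'etale
neighborhood of $y$. We omit the factor $\A^k$ when pulling back along $g$.

\begin{lemma}\label{chart}
Let $g$ be a chart at $y$. After shrinking, the following hold.

(a) There is a model with $X_{Y'} = g^*X_\Sigma$, such that each $g^{-1}(E_v)$ is
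irreducible and maps to $E(v)$.

(b) There is an $\alpha$-twisted line bundle on $X_{Y'}$.
\end{lemma}
\textit{Proof.} (a) A toric resolution shows that the exceptional divisors of
discrepancy zero over $Y_\sigma$ are the toric divisors $E_v$, $v \in S^\circ$. Its
pullback shows that the exceptional divisors of $X_{Y'}$ are the components of
their preimages. The center of $E_v$ on $Y_\sigma$ is normal and contains $0$, and
$E_v$ has connected fibers over it. So after shrinking each preimage is
irreducible. This defines $E(v)$.

We have $X = Proj \bigoplus_{j \geq 0} f_*\cO(-j\omega)$. The ideal
$f_*\cO(-j\omega)$ is defined by orders of vanishing. On $Y'$ it is therefore the
pullback of the monomial ideal spanned by $M \cap jP$, where
$$
P = \{m \in M_\R : \langle m, v \rangle \geq \omega_v \textrm{ for all } v \in S\}.
$$
Hence $X_{Y'}$ is the pullback of the toric variety of $P$. This variety is smooth
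and crepant near the fiber over $0$, hence everywhere, and all the $E_v$ are
divisors on it. So its fan is unimodular with generators $S$, and each of the
above inequalities defines a facet. This is the required strict concavity.

(b) Since $X_\Sigma$ has an open subset $\A^n$, its Brauer group vanishes. Thus
$H^2(X_\Sigma, \mu_{m_0})$ is generated by line bundles. A contracting
$\C^*$-action identifies this group with the cohomology of the fiber over $0$. By
proper base change and the Kummer sequence, the pullback of $X$ to the strict
henselization at $y$ has no $m_0$-torsion in its Brauer group. $\square$

\bigskip
\noindent
We regard the category of an open subset as a full subcategory, by direct image.
For $\tau \in \Sigma$ let $\cU_\tau \subset X_\Sigma$ be the toric affine open subset.

\begin{lemma}\label{linear}
(a) Let $Z$, $Z'$ be smooth toric varieties or canonical toric stacks, proper and
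birational over an affine toric variety $Spec\ R$ with torus $\T$. An equivalence
$D(Z) \to D(Z')$ which is the identity on $D(\T)$ has a unique $R$-linear structure.

(b) If an autoequivalence of $D(X_\Sigma)$ is the identity on $D(\T)$ and maps each
$D(\cU_\tau)$ onto itself, then it is the tensor product with a line bundle.
\end{lemma}
\textit{Proof.} (a) An $R$-linear structure on a category is an $E_2$-map from $R$
to its Hochschild cochains, cf. \cite[App. D]{Lu}. Here $HH^{<0} = 0$ and
$HH^0 = R$. So the space of such maps is the discrete set of algebra maps
$R \to R$. The equivalence acts trivially on $HH^0$, since $R \subset \C[M]$.

(b) By (a), the restriction to $D(\cU_\tau)$ is linear over $\cO(\cU_\tau)$. So it is
the tensor product with an invertible complex, which is a line bundle because it
is one over $\T$. Thus the kernel of the functor, cf. \cite{To1}, restricts on each
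$\cU_\tau \times X_\Sigma$ to a line bundle on the diagonal. $\square$

\section{Potentials and sheaves on a torus}

Fix a lattice $N$ as above. Let $Q = M_\R/M$, so that $T^*Q = Q \times N_\R$ has
coordinates $(\theta, p)$. Put $\chi_v(\theta) = e^{2\pi i \langle \theta, v \rangle}$.
Let $Sh(Q)$ be the derived $\infty$-category of all sheaves of vector spaces on $Q$.
We write $SS(F)$ for the microsupport \textit{with the zero section removed}, and
$Sh_Z$ for the subcategory defined by $SS(F) \subset Z$. For an open interval $I$,
let $q: Q \times I \to Q$ be the projection and $(t, \nu)$ the coordinates on $T^*I$.

We use three facts. See \cite{KS} for the first and third,
\cite[Section 3.4]{GKS} for the second, and \cite{Kuo} for unbounded complexes.
\begin{enumerate}
\item[(S1)] If $Z$ is closed and conic, then $Sh_Z$ is closed under limits and
colimits, and its inclusion into $Sh(Q)$ has a left adjoint $L_Z$.

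\item[(S2)] Let $H_t(\theta, p)$ be a real function, smooth for $p \neq 0$, $t \in I$,
and homogeneous of degree one in $p$. Call a sheaf $\widetilde F$ on $Q \times I$ an
\textit{$H$-family} if $SS(\widetilde F) \subset \{p \neq 0,\ \nu = H_t\}$. For each
$t$, the restriction $\widetilde F \mapsto F_t$ to $Q \times t$ is an equivalence
from $H$-families to $Sh(Q)$. The sets $SS(F_t)$ are the slices of
$SS(\widetilde F)$, and they are moved by the flow
$\dot\theta = -\partial_p H$, $\dot p = \partial_\theta H$.

\item[(S3)] If $\nu \leq 0$ on the microsupport of a sheaf $\widetilde F$ on
$Q \times \R$, then $q_!(\widetilde F|_{Q \times (t, t']}) = 0$ for all $t < t'$.
\end{enumerate}
Put $F_I = q_!(\widetilde F|_{Q \times I})[1]$. In the situation of (S3) we get
$F_{(t, t')} \simeq F_{t'}$. Hence $F_{(t, \infty)}$ is a colimit of the sheaves
$F_{t'}$ as $t' \to \infty$.

\begin{lemma}\label{hom}
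Let $\widetilde F$ be an $H$-family over $I$ and $F' \in Sh(Q)$. Assume that either

(a) $H_t = 0$ on $SS(F')$ for all $t \in I$, or

(b) $SS(F_t) \cap SS(F') = \varnothing$ for all $t \in I$.

\noindent
Then $RHom(F_I, F') \simeq RHom(F_t, F')$ naturally, for each $t \in I$.
\end{lemma}
\textit{Proof.} By adjunction the left side is $RHom(\widetilde F, q^*F')$, which
maps to the right side by restriction. In case (a) the sheaf $q^*F'$ is an
$H$-family, and (S2) applies. In case (b), multiply $H$ by a smooth function of
degree zero which equals $1$ on $SS(F_t)$ and $0$ on $SS(F')$ for each $t$. Then
$\widetilde F$ is still a family, and we are in case (a). $\square$

\bigskip
\noindent
A \textit{potential} is a function $W = \sum_{v \in S} a_v(p) \chi_v(\theta)$. Here the
$a_v$ are smooth complex functions on $\{h > 0\}$, homogeneous of degree one, and
$a_v$ vanishes on each face of $\sigma$ not containing $v$. If the same vanishing
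holds for the faces of a simplicial cone $\tau \subset \sigma$, we say that $W$ is
\textit{adapted} to $\tau$. Let $\partial_w$ be the derivative in the variable $p$
along $w$, extended linearly to complex $w$. Put
$$
u = \re W, \qquad \xi = \sum a_v \chi_v\, v \in \C^n, \qquad
J = \re\, \partial_{\bar\xi} W.
$$
Fix $0 < \lambda \leq 1/2$. Call $W$ \textit{admissible} if $J \geq \lambda^2 h$ for
$p \in \sigma \setminus 0$. Then put
$$
Z(W) = \{p \in \sigma \setminus 0,\ \im W = 0,\ u \geq \lambda h\},
\qquad \cC(W) = Sh_{Z(W)}.
$$

The \textit{flow of $W$} is the flow of $H = \im W/2\pi$, cut off outside a conic
neighborhood of $\sigma$. Since $\partial_\theta W = 2\pi i \xi$, over $\sigma$ it
satisfies
\begin{equation}\label{flow}
\dot p = \re \xi, \quad \dot h = u, \quad \dot u = J, \quad
\frac{d}{dt} \im W = 0, \quad
\frac{d}{dt}\, \frac{u}{h} \geq \lambda^2 - \Big(\frac{u}{h}\Big)^2.
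\end{equation}
If $W$ is adapted to $\tau$, then $\dot p$ is tangent to every face of $\tau$, so the
flow preserves $Q \times \tau$. In particular it preserves $Q \times \sigma$.

Let $T_s$ be the translation $\theta \mapsto \theta + sh/2\pi$, and also the direct
image under it. As $h = 1$ on $S$, we have $W \circ T_s = e^{is} W$. Call $W$ and $W'$
\textit{close} if $|W - W'| \leq \lambda h/10$ over $\sigma$. In this case the
\textit{step} from $W$ to $W'$ is the functor
$$
L_{Z(W')} \circ T_{-\pi/4}: \cC(W) \to \cC(W').
$$

\begin{theorem}\label{step}
Let $W$, $W'$ be admissible and close. The steps from $W$ to $W'$ and from $W'$ to $W$
are mutually inverse equivalences. They are the identity on local systems. If both
potentials are adapted to $\tau$, both steps preserve the condition
$SS(F) \subset Q \times \tau$.
\end{theorem}
\textit{Proof.} Denote the two steps by $\Psi$ and $\Psi'$. On $T_{\pm\pi/4}Z(W)$ we
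have $W = |W| e^{\pm i\pi/4}$ with $|W| \geq \lambda h$. Hence
\begin{equation}\label{sides}
\re W' > \lambda h/2 \quad \textrm{and} \quad \pm \im W' > 0
\qquad \textrm{on } T_{\pm\pi/4}Z(W).
\end{equation}
Let $F \in \cC(W)$. Let $\widetilde F$ be the family over $\R$, for the flow of $W'$,
with $F_0 = T_{-\pi/4}F$. Since $\im W'$ is conserved, it is negative on every
$SS(F_t)$. So (S3) applies. Put $I = (-1, \infty)$.

By \eqref{flow} and \eqref{sides}, for $t \geq 0$ the ratio $\re W'/h$ on $SS(F_t)$ is
bounded below by the solution of $\dot z = \lambda^2 - z^2$ with $z(0) = \lambda/2$.
This solution increases to $\lambda$. It follows that $h$ grows at least like
$e^{\lambda t/2}$, so $\im W'/h \to 0$ uniformly. Thus $SS(F_t)$ eventually lies in
any given closed conic neighborhood of $Z(W')$. By (S1) and (S3) we get
$F_I \in \cC(W')$. Lemma \ref{hom}(a) now shows that
$$
F_I \simeq L_{Z(W')} F_0 = \Psi F.
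$$
This gives the assertion about $\tau$, again by (S1). The assertion about local
systems holds because they lie in every $Sh_Z$ and $T_s$ is isotopic to the identity.

Now let $F' \in \cC(W)$. By \eqref{sides}, no $SS(F_t)$ meets $SS(T_{\pi/4}F')$. So
Lemma \ref{hom}(b) gives
\begin{align*}
RHom(\Psi'\Psi F, F') &\simeq RHom(F_I, T_{\pi/4}F') \\
&\simeq RHom(F_0, T_{\pi/4}F') \simeq RHom(T_{-\pi/2}F, F').
\end{align*}
Finally, the sheaves $T_sF$ form a family for the negative Hamiltonian $-h/2\pi$.
For $-\pi < s < 0$ we have $\arg W = s$ on $SS(T_sF)$, so this set misses $Z(W)$.
Apply Lemma \ref{hom}(b) and (S3) to the interval $(-\pi, 0)$. The last term above
becomes $RHom(F, F')$. All the isomorphisms are natural, so $\Psi'\Psi \simeq id$.
The roles of $W$ and $W'$ are symmetric. $\square$

\bigskip
\noindent
For a simplicial cone $\tau$ with generators $v_1, \ldots, v_r \in S$, let
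$\Lambda_\tau$ be the set of $(\theta, p)$ such that
$p = \sum z_j v_j \in \tau \setminus 0$ and $\chi_{v_j}(\theta) = 1$ whenever $z_j > 0$.

\begin{lemma}\label{orb}
The potential $W_{orb} = \sum p_j \chi_{e_j}$ is admissible, and
$\cC(W_{orb}) = Sh_{\Lambda_\sigma}$.
\end{lemma}
\textit{Proof.} We have $J = h$, and $W_{orb} = h$ on $\Lambda_\sigma$. It remains to
show that $SS(F) \subset \Lambda_\sigma$ for $F \in \cC(W_{orb})$. Since $q^*F$ is a
family for the flow, $SS(F)$ is a union of complete orbits. On such an orbit
$\dot h \geq \lambda h$, so $h \to 0$ as $t \to -\infty$. Writing
$\chi_{e_j} = e^{i\vartheta_j}$, the flow is
$$
\dot p_j = p_j \cos\vartheta_j, \qquad \dot\vartheta_j = -\sin\vartheta_j.
$$
Each $p_j \sin\vartheta_j$ is conserved, hence zero. If $p_j > 0$ and
$\chi_{e_j} = -1$, then $p_j \to \infty$ as $t \to -\infty$, which is impossible.
$\square$

\section{Construction of potentials}

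Fix a model. Let $c \in \C^{S^\circ}$ and put $c_{e_j} = 1$. For $x \in \sigma$ write
$x^v = \prod x_j^{v_j}$, with $0^0 = 1$. The moment map
$$
x \mapsto p = \sum_{v \in S} |c_v|\, x^v\, v
$$
is a diffeomorphism of the relative interior of each face of $\sigma$ onto itself,
cf. \cite[Section 4.2]{Fu}. Since $x_j \leq p_j$, the continuous bijection
$(c, x) \mapsto (c, p)$ is proper, hence a homeomorphism. So we can regard
$$
a_v = c_v x^v, \qquad \rho_v = |a_v|
$$
as continuous functions of $(c, p)$. They are homogeneous of degree one in $p$, and
$\sum \rho_v = h$. Define $W_c$, $\xi_c$ and (on each open face) $J_c$ by the formulas
of Section 3. The function $W_c$ is not yet a potential, as it need not be smooth
along the boundary of $\sigma$. Below, $C$ denotes constants independent of $c$.

\begin{lemma}\label{moment}
(a) The functions $a_v$ are $C$-Lipschitz on $\sigma$.

(b) On each open face, $J_c \geq |\xi_c|^2/h$ and
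$|\partial_{\bar\xi_c} a_v|^2 \leq C \rho_v h$.

(c) If $|c_v| = e^{t\omega_v}$ for all $v$ and $t \to \infty$, then $\rho_v \to \ell_v$
uniformly on $\sigma \cap \{h = 1\}$.
\end{lemma}
\textit{Proof.} Work on an open face. There $x^v = e^{\langle \eta, v \rangle}$ for the
$v$ in that face, where $\eta = \log x$. So $dp = K d\eta$, where
$K = \sum \rho_v v v^T$ is positive definite on the span of the face. Hence
$$
\partial_w a_v = a_v\, v^T K^{-1} w.
$$
By Cramer's rule and the Cauchy--Binet formula, the vector
$(\rho_v v^T K^{-1} w)_v$ is a convex combination of the coordinate vectors of $w$ in
the bases $B \subset S$ of that span, cf. \cite{BT}. The weight of $B$ is
proportional to $\det(B)^2 \prod_{v \in B} \rho_v$. This proves (a).

Next, the same formula gives
$$
J_c = \xi_c^T K^{-1} \bar\xi_c = \sum \rho_v\, |v^T K^{-1} \bar\xi_c|^2.
$$
The trace of $K$ is at most $h$, which gives the first inequality of (b). Also
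$J_c \leq Ch$ by (a), which gives the second.

For (c), take $h(p) = 1$. Since $\sum (\rho_v - \ell_v) v = 0$ and $\rho_v \leq 1$,
$$
t \sum (\rho_v - \ell_v)\, \omega_v = \sum (\rho_v - \ell_v) \log \rho_v
\geq \sum \rho_v \log \rho_v \geq -\log |S|.
$$
So every limit point of $(p, \rho)$ gives equality in \eqref{concave}. Compactness
finishes the proof. $\square$

\bigskip
\noindent
We smooth $W_c$ by a formula which is the same for all models. Fix a smooth function
$\zeta: \R \to [0,1]$, equal to $0$ on $(-\infty, 1]$ and to $1$ on $[2, \infty)$. Take
small $\delta, \varepsilon > 0$. Let $\mu$ be the product of $n$ copies of one smooth
probability density supported in $[\varepsilon, 2\varepsilon]$. Put
$$
a'_v = a_v\, \zeta\Big(\frac{\rho_v}{\delta h}\Big), \qquad
r_s(p) = (p - h(p)s)_+, \qquad
\widetilde a_v(p) = \int a'_v(r_s(p))\, \mu(s)\, ds,
$$
where the positive part is taken coordinatewise. The substitution
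$s \mapsto p - h(p)s$ shows that $\widetilde a_v$ is smooth for $h > 0$. The map $r_s$
preserves every face. Hence $\widetilde W_c = \sum \widetilde a_v \chi_v$ is a
potential, and its restriction over a face is the potential constructed for that
face. It depends continuously on $c$, uniformly on $\sigma \cap \{h = 1\}$.

\begin{lemma}\label{smooth}
Let $\delta$, $\varepsilon$ be small enough in terms of $N$ and $\lambda$. Then
$|\widetilde W_c - W_c| \leq \lambda h/10$ over $\sigma$ for all $c$. If
$|\xi_c| \geq 2\lambda h$ on $Q \times \sigma$, then $\widetilde W_c$ is admissible.
\end{lemma}
\textit{Proof.} We have $a'_v = a_v$ where $\rho_v \geq 2\delta h$. Elsewhere
$|a'_v - a_v| \leq 2\delta h$ and
$$
|\partial_w a'_v - \partial_w a_v| \leq C(|\partial_w a_v| + \delta |w|).
$$
By Lemma \ref{moment}, the $a'_v$ are $C$-Lipschitz, and the function
$W' = \sum a'_v \chi_v$ satisfies, on each open face,
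\begin{equation}\label{cut}
\re\, \partial_{\bar\xi_c} W' \geq (4\lambda^2 - C\sqrt{\delta})\, h.
\end{equation}
Fix $\theta$ and $p \in \sigma$ with $h(p) = 1$, and put $p' = r_s(p)$. Then
$|p' - p| \leq C\varepsilon$, and we may assume $h(p') \geq 1/2$. So
$\widetilde a_v(p)$ differs from both $a_v(p)$ and $a_v(p')$ by at most
$C(\delta + \varepsilon)$. This gives the first assertion.

Let $w$ be the complex conjugate of the vector $\xi$ of $\widetilde W_c$ at
$(\theta, p)$. For almost all $s$, the map $r_s$ is linear near $p$, with values in the
open face containing $p'$. Its differential sends $w$ to the coordinate projection
$w'$ of $w - h(w)s$ onto the span of that face. The vector $\bar\xi_c(p')$ lies in this
span, so $|w' - \bar\xi_c(p')| \leq C(\delta + \varepsilon)$. The Lipschitz bound
allows us to differentiate under the integral. With \eqref{cut} it gives
$$
\re\, \partial_w \widetilde W_c(p) = \int \re\, \partial_{w'} W'(p')\, \mu(s)\, ds
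\geq 2\lambda^2 - C(\sqrt{\delta} + \varepsilon) \geq \lambda^2. \quad \square
$$

\section{The toric case}

We recall the coherent-constructible correspondence of \cite{FLTZ1} and \cite{Ku}.
Let $\tau$ be a face of $\sigma$ or a cone of $\Sigma$, with generators
$v_1, \ldots, v_r$. Let $\cU_\tau$ be the corresponding open part of $\cX_\sigma$ or of
$X_\Sigma$. Then $D(\cU_\tau)$ consists of the $\Z^r$-graded complexes of modules over
$\C[x_1, \ldots, x_r][M]$, where $x_j$ has the $j$-th basis vector as its degree and
$m \in M$ has degree $-(\langle m, v_j \rangle)_j$.

Such a module defines an $M$-equivariant sheaf on $M_\R$. Its stalk at $\theta$ is the
component of degree $-(\lfloor \langle \theta, v_j \rangle \rfloor)_j$, and its
generization maps are the $x_j$. This gives an equivalence
$$
\kappa_\tau: D(\cU_\tau) \to Sh_{\Lambda_\tau}.
$$
Direct image from a face of $\tau$ becomes the inclusion of sheaf categories. In
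particular $D(\T)$ becomes the category of local systems. For $d \in \Z^n$, let $t_d$
be the translation of $Q$ by $d$. The formula for the stalks shows that
\begin{equation}\label{translate}
t_d^*\, \kappa_\sigma(F) \simeq \kappa_\sigma(F \otimes \cO(-D_d)).
\end{equation}
Put $\Lambda_\Sigma = \bigcup_{\tau \in \Sigma} \Lambda_\tau$. Kuwagaki's theorem
\cite[Theorems 1.3 and 1.4]{Ku} says that the $\kappa_\tau$ glue to an equivalence
$$
\kappa_\Sigma: D(X_\Sigma) \to Sh_{\Lambda_\Sigma}, \qquad
F \mapsto \lim_{\tau \in \Sigma} \kappa_\tau(F|_{\cU_\tau}).
$$
(Our conventions differ from his by $\theta \mapsto -\theta$ and a shift.) By this
formula, $\kappa_\Sigma$ is compatible with lattice isomorphisms, with products by
tori, and with direct images from toric open subsets. In particular it identifies
$D(\cU_\tau)$ with $Sh_{\Lambda_\Sigma} \cap Sh_{Q \times \tau}$.

A \textit{phase} for a model is a function $\beta: S^\circ \to m_0^{-2}\Z/\Z$. For
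$d \in \Z^n$, write $\beta + d$ for the phase $v \mapsto \beta_v + \langle d, v \rangle$.
We write $\Phi \sim \Phi'$ if two linear equivalences become isomorphic after one of
them is tensored with a line bundle on the target.

\begin{theorem}\label{toric}
One can attach to every model and every phase $\beta$ an $R$-linear equivalence
$\Phi_\beta: D(\cX_\sigma) \to D(X_\Sigma)$, equal to the identity over the smooth locus
of $Y_\sigma$, so that the following hold.

(a) Up to $\sim$, the construction commutes with permutations of the coordinates.

(b) $\Phi_{\beta + d}(- \otimes \cO(-D_d)) \sim \Phi_\beta$ for all $d \in \Z^n$.

(c) For each face $\phi$, over $Y_\phi \times \T'$ we have
$\Phi_\beta \sim \Phi_{\beta|_\phi} \otimes id_{D(\T')}$.
\end{theorem}
\textit{Proof. Step 1: the path.} All choices in this step are made simultaneously for
the finitely many models and phases. A point $\mathbf{y} \in \C^{\mathbf{E}}$ gives
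coefficients
$$
c_v(\mathbf{y}, \beta) = \mathbf{y}_{E(v)}\, e^{2\pi i \beta_v}.
$$
Substitute $z_j = x_j^{1/m_0} e^{2\pi i \theta_j/m_0}$. The components of
$\xi_c = \sum c_v z^{m_0 v} v$ become $n$ forms of degree $m_0$ in $z \in \C^n$. At
$\mathbf{y} = 0$ they are the $z_j^{m_0}$, so their resultant is a polynomial in
$\mathbf{y}$ which does not vanish at $0$. Let $\Omega \subset \C^{\mathbf{E}}$ be the set
where $\xi_c \neq 0$ for all $p \neq 0$, all models and all phases. It is the
complement of the zeros of these resultants. So it is path connected and contains $0$.

The generators of a cone of $\Sigma$ are linearly independent. Hence, by
Lemma \ref{moment}(c), there is a $t_0$ such that $|\xi_c|/h$ is bounded away from zero
uniformly over all $c$ with $|c_v| = e^{t\omega_v}$ and $t \geq t_0$. Join $0$ to
$(e^{t_0\omega_E})_E$ by a path in $\Omega$. By compactness we can fix $\lambda$ such
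that $|\xi_c| \geq 2\lambda h$ along this path, and for all $c$ as in the previous
sentence but one.

Choose $\delta$ and $\varepsilon$ as in Lemma \ref{smooth}, with $\varepsilon$ so small
that $|a_v(r_s(p)) - a_v(p)| \leq \delta h(p)/4$ on $\sigma$. Then choose
$t_1 \geq t_0$ such that $|\rho_v - \ell_v| \leq \delta h/4$ for $t = t_1$. For
$\gamma \in (\R/\Z)^{S^\circ}$, let $W^\gamma$ be the admissible potential
$\widetilde W_c$ with $c_v = e^{t_1\omega_v + 2\pi i \gamma_v}$.

If $\ell_v(p) = 0$, then
$\rho_v(r_s(p)) \leq \delta h(p)/2 \leq \delta h(r_s(p))$, so $\widetilde a_v(p) = 0$.
Thus \textit{each $W^\gamma$ is adapted to every cone of $\Sigma$}. On
$\Lambda_\Sigma$ we therefore have $W^0 = \sum \widetilde a_v \geq h - \lambda h/10$.
Hence $\Lambda_\Sigma \subset Z(W^0)$.

Continue the path along $(e^{t\omega_E})_E$ up to $t = t_1$. Subdivide it so finely that
consecutive potentials $\widetilde W_{c(\mathbf{y}, \beta)}$ are close, for all models
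and phases. The first of them is close to $W_{orb}$. Composing the steps, we obtain
from Theorem \ref{step} and Lemma \ref{orb} an equivalence
$$
\Pi_\beta: Sh_{\Lambda_\sigma} \to \cC(W^\beta).
$$
Since $(\R/\Z)^{S^\circ}$ is connected, we can also choose a composition of steps
between potentials $W^\gamma$,
$$
\Xi_\beta: \cC(W^\beta) \to \cC(W^0).
$$
This last choice is arbitrary and is made separately for each model and phase.

\medskip
\noindent
\textit{Step 2: $\cC(W^0) = Sh_{\Lambda_\Sigma}$.} The inclusion
$Sh_{\Lambda_\Sigma} \subset \cC(W^0)$ gives a fully faithful functor
$$
\iota = \kappa_\sigma^{-1} \Pi_0^{-1} \kappa_\Sigma: D(X_\Sigma) \to D(\cX_\sigma),
$$
equal to the identity on $D(\T)$. By (S1) it preserves colimits and has a left adjoint
$\iota^L$. Hence $\iota^L$ preserves perfect complexes. An element of $R$, acting on the
objects $\iota F$, gives an endomorphism of the identity functor of $D(X_\Sigma)$, that
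is, a function on $X_\Sigma$. Restricting to $\T$, we see that it is the same element
of $R$.

Let $\cP = \cO \otimes \C[A]$ be the projective generator on $\cX_\sigma$. For perfect
$F$, the complex $RHom(\cP, \iota F) = RHom(\iota^L \cP, F)$ has bounded, finitely
generated cohomology over $R$, because $X_\Sigma \to Y_\sigma$ is proper. So $\iota$
preserves perfect complexes too.

Thus $D^b(\cX_\sigma)$ has a semiorthogonal decomposition into $\iota D^b(X_\Sigma)$ and
its left orthogonal. Since $A \subset SL(n, \C)$, duality gives
$$
RHom(F', F) \simeq RHom_R(RHom(F, F'), R)
$$
in $D^b(\cX_\sigma)$. So the decomposition is orthogonal, and it defines a central
idempotent of $End(\cP)$. The center of this algebra is the domain $R$. Hence the
complement is zero and $\iota$ is an equivalence.

\medskip
\noindent
\textit{Step 3: the properties.} Put
$\Phi_\beta = \kappa_\Sigma^{-1}\, \Xi_\beta \Pi_\beta\, \kappa_\sigma$. It is $R$-linear
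by Lemma \ref{linear}(a). We make the following observation.
\begin{enumerate}
\item[($*$)] An autoequivalence of $\cC(W^0)$ composed of steps between potentials
$W^\gamma$ and of translations corresponds to the tensor product with a line bundle
on $X_\Sigma$.
\end{enumerate}
Indeed, it is the identity on local systems, and both it and its inverse preserve
$Sh_{Q \times \tau}$ for all $\tau \in \Sigma$. So Lemma \ref{linear}(b) applies.

By ($*$), the choice of $\Xi_\beta$ does not matter up to $\sim$. Everything else is
symmetric in the coordinates, which proves (a).

The functions $\rho_v$ depend only on the $|c_v|$. So
$\widetilde W_{c(\mathbf{y}, \beta)} \circ t_d = \widetilde W_{c(\mathbf{y}, \beta + d)}$
and $W_{orb} \circ t_d = W_{orb}$. Therefore
$\Pi_{\beta + d}\, t_d^* \simeq t_d^*\, \Pi_\beta$. Now (b) follows from
\eqref{translate} and from ($*$) applied to $\Xi_{\beta + d}\, t_d^*\, \Xi_\beta^{-1}$.

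For (c), write $Q = Q_\phi \times Q'$. On both sides, the category over
$Y_\phi \times \T'$ is cut out by the condition $SS(F) \subset Q \times \phi$. Sheaves
satisfying it are local systems on $Q'$ with values in $Sh_{Q_\phi \times \phi}$. Every
step preserves the condition, by Theorem \ref{step}. So on such sheaves the step to
$W'$ equals $L_{Z(W') \cap (Q \times \phi)}\, T_{-\pi/4}$.

The set $Z(W') \cap (Q \times \phi)$ is the product of $Q'$ with the set $Z$ of the face
potential, and translations of $Q'$ act trivially on local systems. Hence the step is
the step for $\phi$, tensored with the identity. Thus $\Pi_\beta$ restricts to
$\Pi_{\beta|_\phi} \otimes id$, and $\Xi_\beta$ restricts to
$\Xi_{\beta|_\phi} \otimes id$ for one of the allowed choices. This proves (c). In all
three cases the isomorphisms are linear, by Lemma \ref{linear}(a).

Finally, over the smooth locus of $Y_\sigma$ the linear equivalence $\Phi_\beta$ is the
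tensor product with a line bundle. Extend this bundle to $X_\Sigma$ and tensor
$\Phi_\beta$ with its inverse. This does not affect (a)--(c). $\square$

\section{Gluing}

Let $Y'$ be affine and \'etale over $Y$, with smooth locus $Y'_0$. Call a $Y'$-linear
equivalence $D(\cX_{Y'}, \alpha) \to D(X_{Y'}, \alpha)$ \textit{normalized} if it is
equipped with an isomorphism to the identity over $Y'_0$.

The kernel of an identity functor is the structure sheaf of the diagonal, which has
no negative self-extensions. So the automorphisms of a linear equivalence form the
discrete group $\cO(Y')^*$. The same holds over $Y'_0$, and
$\cO(Y'_0)^* = \cO(Y')^*$. Hence a normalized equivalence has no automorphisms, and its
isomorphism class is determined by that of the underlying functor. Linear categories
and functors satisfy \'etale descent, cf. \cite{To2}, \cite[App. D]{Lu}. Therefore the
isomorphism classes of normalized equivalences form a sheaf of sets $\mathcal{E}$ on
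$Y$. Theorem \ref{stack} asserts that $\mathcal{E}$ has a global section.

Changes of chart are not toric, so we need a rigidity statement.

\begin{lemma}\label{rigid}
Let $\Delta \subset \A^1$ be Zariski open, and let
$g_s: Y' \to Y_\sigma \times \A^k$, $s \in \Delta$, be an algebraic family of maps. Assume
that near $y \times \Delta$ the map $(g_s, s)$ is \'etale and pulls $X_\Sigma$ back to
$X_{Y'} \times \Delta$. Then the germ at $y$ of the equivalence $g_s^*\Phi_\beta$ does not
depend on $s$, up to isomorphism.
\end{lemma}
\textit{Proof.} Since $\Delta$ is connected, it suffices to show that the germ is constant
near a given $s_0$. Let $B \subset Y' \times \Delta$ be a small affine neighborhood of
$(y, s_0)$. Pull back $\Phi_\beta$ by the family $g_s$ and by the constant family $g_{s_0}$.
The two results differ by a $B$-linear autoequivalence $\Theta$ of $D(\cX_B)$. It is the
identity over the smooth locus of $B$, and also over $s = s_0$.

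Let $\cP$ be the pullback of the projective generator. The perfect complex $\Theta(\cP)$
restricts to a vector bundle at $s = s_0$. So it is a vector bundle once $B$ is made
smaller. Over the smooth locus we have an isomorphism $\Theta(\cP) \simeq \cP$ commuting
with $End(\cP)$. It extends to $\cX_B$, which is smooth, because the complement has
codimension $\geq 2$. Thus the $End(\cP)$-bimodule which defines $\Theta$ is the diagonal
bimodule, and $\Theta \simeq id$. $\square$

\bigskip
\noindent
\textit{Proof of Theorem \ref{stack}.} Let $\mathcal{D}$ be the sheaf on $Y$ whose sections
over $Y'$ are the exceptional divisors on $X_{Y'}$. It acts on $\mathcal{E}$ by tensor
product. The action is free, since a nonzero exceptional divisor is not principal. The
sheaf $\mathcal{D}$ is the sum of the direct images of $\Z$ from the normalizations
$\widetilde E$ of the divisors $E \in \mathbf{E}$. Hence
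$$
H^1(Y, \mathcal{D}) \subset \bigoplus_E H^1_{\acute{e}t}(\widetilde E, \Z) = 0.
$$
So it suffices to construct a global section of the quotient sheaf
$\mathcal{E}/\mathcal{D}$.

\medskip
\noindent
\textit{Local sections.} Fix an $m_0\alpha$-twisted line bundle $\mathcal{N}$ on all of $X$.
Let $g$ be a chart at $y$ and $\cL$ an $\alpha$-twisted line bundle on $X_{Y'}$, as in
Lemma \ref{chart}. Let $\widehat{\cL}$ be the twisted line bundle on $\cX_{Y'}$ which
agrees with $\cL$ on $Y'_0$. Write $\cL^{m_0} \otimes \mathcal{N}^{-1} \simeq \cO(B)$ for a
divisor $B$. The exceptional $\mathbb{Q}$-divisor
$$
\frac{1}{m_0}\, (f^* f_* B - B)
$$
does not depend on the choice of $B$. Its coefficients along the divisors $g^{-1}(E_v)$
define a phase $\beta$. Let $\Phi(g, \cL)$ be the section of $\mathcal{E}/\mathcal{D}$
over $Y'$ given by the normalized equivalence
$$
F \mapsto (g^*\Phi_\beta)(F \otimes \widehat{\cL}^{-1}) \otimes \cL.
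$$
Note that two normalized equivalences related by $\sim$ differ by a line bundle which is
trivial on $Y'_0$. So they define the same section of $\mathcal{E}/\mathcal{D}$.

Let $y' \in Y'$ be another point, mapping to the torus orbit of a face $\phi$. Near $y'$,
the map $g$ takes values in $Y_\phi \times \T' \times \A^k$. Embedding $\T'$ into an affine
space, we get a chart at $y'$ with model $\phi$ and phase $\beta|_\phi$. By
Theorem \ref{toric}(c), this chart defines the germ of $\Phi(g, \cL)$ at $y'$. Therefore
the local sections glue, once we show that the germ of $\Phi(g, \cL)$ at $y$ depends
neither on $\cL$ nor on the chart $g$ at $y$.

\medskip
\noindent
\textit{Independence of $\cL$.} Replace $\cL$ by $\cL(B_1)$. The local class group at $y$ is
generated by the $g^*D_j$. So after shrinking, $f_*B_1$ is linearly equivalent to $g^*D_d$
for some $d \in \Z^n$. Then $\widehat{\cL}$ is replaced by $\widehat{\cL}(g^*D_d)$. The phase
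changes by the coefficients of $f^*f_*B_1 - B_1$, which are $\langle d, v \rangle$ modulo
$\Z$. By Theorem \ref{toric}(b) the germ is unchanged.

\medskip
\noindent
\textit{Independence of $g$.} Call a chart \textit{minimal} if $A$ fixes no nonzero vector
of $\C^n$. For any chart we can write $Y_\sigma = Y_\phi \times \A^j$, where $\A^j$ consists
of the coordinates fixed by $A$. Thus $g$ can also be viewed as a minimal chart, with model
$\phi$. Let $g_s$ be $g$ followed by the translation of $\A^j$ by $(s, \ldots, s)$. By
Lemma \ref{rigid}, $g^*\Phi_\beta$ and $g_1^*\Phi_\beta$ have the same germ at $y$. But
$g_1(y)$ lies over $Y_\phi \times (\C^*)^j$. So, by Theorem \ref{toric}(c), the two ways of
viewing $g$ give the same germ.

It remains to compare two minimal charts $g_0$ and $g_1$. After shrinking, write
$\cX_{Y'} = [U'/A]$, where $A$ fixes the point $x$ over $y$. The charts lift to \'etale maps
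$\widetilde g_0, \widetilde g_1: U' \to \C^n \times \A^k$, each equivariant for a diagonal
action of $A$ on $\C^n$. In both cases $\C^n$ is the sum of the nontrivial characters
occurring in $T_xU'$. By Theorem \ref{toric}(a) we may assume that the two actions coincide.
Put
$$
\widetilde g_s = (1 - s)\, \widetilde g_0 + s\, \widetilde g_1,
$$
and let $\Delta$ be the set of $s$ for which this equivariant map is \'etale at $x$. It is
Zariski open and contains $0$ and $1$.

The induced maps $g_s$ are charts at $y$, and $(g_s, s)$ is a chart for $Y' \times \Delta$ at
each point of $y \times \Delta$. Apply Lemma \ref{chart}(a) to $X_{Y'} \times \Delta$. It shows
that the divisor of $X_{Y'}$ which $g_s$ attaches to $v \in S^\circ$ is locally constant in $s$.
So all the $g_s$ have the same model and the same phase, and the hypothesis of
Lemma \ref{rigid} holds. Hence $g_0$ and $g_1$ give the same germ. $\square$

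\section{An example}

We give an instance of Theorem \ref{main} in which $\alpha$ does not come from $U/G$. In such a
case the equivalence cannot be obtained by twisting an untwisted one over the base.

Let the Klein four-group $\Gamma$ act on $\C^4$ by its regular permutation representation, and on
an elliptic curve $E$ by translations. Let $A \simeq (\Z/4)^3$ be the group of diagonal matrices
in $SL(4, \C)$ of order dividing $4$. Put
$$
G = A \rtimes \Gamma, \qquad U = \C^4 \times E.
$$
All stabilizers lie in $A$. The simplex of this model is $\{k_j \geq 0,\ \sum k_j = 4\}$, where
$k = 4p$. Cut it along the hyperplanes on which one of the functions $k_j$, $k_1 + k_2$,
$k_2 + k_3$ is an integer. The result is the triangulation by alcoves of type $A_3$, which is
regular, unimodular and $\Gamma$-invariant. So $X = (X_\Sigma \times E)/\Gamma$ is a projective
crepant resolution of $U/G$.

The monodromy along $E/\Gamma$ permutes the local exceptional divisors. The interior point
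$(1,1,1,1)$ gives $\dim X \times_{U/G} X \geq 7$, while $\dim X = 5$. So the dimension condition
of \cite{BKR} and \cite{CT} fails.

The character group $A^\vee$ fits into an exact sequence
$$
0 \to \Z/4 \to (\Z/4)[\Gamma] \to A^\vee \to 0.
$$
Hence $H^1(\Gamma', A^\vee) \simeq H^2(\Gamma', \Z/4)$ for all subgroups $\Gamma' \subset \Gamma$.
Take the cup product of two independent homomorphisms $\Gamma \to \Z/2$ and push it into $\Z/4$.
The resulting class is nonzero, as its commutator pairing is nonzero. It vanishes on cyclic
subgroups, since the map $H^2(\Z/2, \Z/2) \to H^2(\Z/2, \Z/4)$ is zero.

Let $\gamma \mapsto \psi_\gamma \in A^\vee$ be a corresponding 1-cocycle. Let $\Gamma$ act on
$A \times \C^*$ by $\gamma(a, z) = (\gamma a,\ z\, \psi_\gamma(\gamma a))$. The semidirect product is
a central extension of $G$. Let $\alpha \in H^2(G, \C^*)$ be its class.

If $\gamma a = a$, then $\psi_\gamma(a) = 1$, because $\psi$ is a coboundary on
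$\langle \gamma \rangle$. So two commuting elements of $G$, one of which has a fixed point, have
commuting lifts. By Theorem 3 of \cite{BP}, a class lies in $B_G(U)$ exactly when it vanishes on
each bicyclic subgroup acting on some irreducible subvariety through a cyclic quotient. On such a
subgroup our commutator pairing is trivial. Hence $\alpha \in B_G(U)$, and Theorem \ref{main} gives
$D^b_{G, \alpha}(U) \simeq D^b(X, \alpha)$.

Now restrict $\alpha$ to the gerbe $[(0 \times E)/G]$ over the curve $E/\Gamma$. Its image in
$H^1(E/\Gamma, A^\vee)$ under the Leray spectral sequence is, up to sign, the inflation of $\psi$,
which is nonzero. For a class pulled back from $U/G$ this image would vanish.

\section{Open problems}

The following cases of the Conjecture and related questions are not settled here.
\begin{enumerate}
\item[(i)] For non-abelian stabilizers we only reach the resolutions of Theorem \ref{tower}. The
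argument of Section 6 uses little beyond the local triviality of $\alpha$ and the three properties in
Theorem \ref{toric}. Is there a family of local equivalences with similar properties for every finite
subgroup of $SL(n, \C)$ whose quotient has a projective crepant resolution?

\item[(ii)] Projectivity gave us the weights $\omega_E$, and with them the end of the path. Given a
non-regular unimodular triangulation $\Sigma$, can $W_{orb}$ be joined through admissible potentials to
a potential $W$ with $\Lambda_\Sigma \subset Z(W)$? By Step 2 of Theorem \ref{toric}, this would
already imply $D^b(\cX_\sigma) \simeq D^b(X_\Sigma)$.

\item[(iii)] Our kernels are defined by a limiting process, and we do not know when they are sheaves.
If one of them is a flat family over $X$, it presents $X$ as a parameter space of projective
$G$-constellations. Can the path always be chosen so that this happens?
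\end{enumerate}

\end{document}
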